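\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\co}{\colon\!}
\newcommand{\lra}{\longrightarrow}
\newcommand{\RR}{\mathbb R}
\newcommand{\fin}{\mathsf{Fin}}
\newcommand{\con}{\mathsf{con}}
\newcommand{\conf}{\textup{conf}}
\newcommand{\emb}{\textup{emb}^t}
\newcommand{\map}{\textup{map}}
\newcommand{\rmap}{\mathbb R\textup{map}}
\newcommand{\Ran}{\textup{Ran}}
\newcommand{\holim}{\textup{holim}}
\newcommand{\id}{\textup{id}}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}

\begin{document}

\title{Cartesian powers and configuration categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

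\begin{abstract}
By work of Boavida de Brito and Weiss, configuration categories describe both derived maps between little disk operads and locally flat embeddings in codimension at least three. They record how points are permuted, how they are forgotten and how they collide. The main result here is that collisions are enough. For all $m,n\ge1$, the space of derived maps $E_m\to E_n$ is weakly equivalent to the space of continuous maps $(\RR^m)^\infty\to(\RR^n)^\infty$ which preserve and reflect equality of coordinates. A closed smooth manifold $M$ has a locally flat embedding in a smooth manifold $N$, of dimension at least $5$ and at least $\dim M+3$, if and only if there is a continuous map $M^k\to N^k$ of that kind for a single large $k$. Isotopy is detected in the same way. No equivariance is assumed.
\end{abstract}
\maketitle

\section{Introduction}
An injective continuous map $f\co M\to N$ has cartesian powers $f^k\co M^k\to N^k$. Two coordinates of $f^k(x)$ are equal exactly when the same two coordinates of $x$ are equal. Let us call any continuous map $M^k\to N^k$ with this property \emph{separating}. It is an old idea to look for embeddings by looking for such maps. For euclidean targets and in the metastable range, Haefliger \cite{Hae} and Weber \cite{Web} succeeded with $k=2$, using maps which are equivariant for the symmetric group.

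Outside that range the known answers involve whole diagrams of maps. The description of the embedding calculus tower in \cite{GKW} uses equivariant maps $M^S\to N^R$ for all $R\subset S$, together with coherent homotopies relating them through the projections. The configuration category $\con(M)$ of \cite{BW} organizes similar information: points can be permuted, they can be forgotten and they can collide. Derived maps $\con(\RR^m)\to\con(\RR^n)$ are the same as derived maps $E_m\to E_n$ of little disk operads. This was proved in \cite{BW} and extended to truncated operads in \cite{W}. Both proofs depend on forgetting points, which is why they need a contractible space of $0$-ary operations.

\smallskip
We show that permuting and forgetting can both be dispensed with. In every codimension, the derived mapping space between configuration categories can be read off from a space of separating maps (theorem~\ref{thm-main}). In particular
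\[ \rmap(E_m,E_n)\;\simeq\;\{\,\textup{separating maps }(\RR^m)^\infty\to(\RR^n)^\infty\,\}. \]
For $m=n$ this is an elementary description of the space of derived automorphisms of $E_n$, since all derived endomorphisms are invertible \cite{HKK}. For closed $M$ and in codimension at least three, one finite power already suffices (theorem~\ref{thm-finite}). That is, if $\dim N\ge5$ and $k$ is large, then $M$ has a locally flat embedding in $N$ if and only if there is a separating map $M^k\to N^k$. Two embeddings are isotopic if and only if their $k$-th powers are homotopic through separating maps.

\smallskip
Melikhov proposed equivariant separating maps of $k$-th powers as the right replacement for Haefliger's condition; see \cite[Conj.1.10]{Me1} for approximation by embeddings and \cite{Me2} for isotopy. Theorem~\ref{thm-finite} confirms this expectation for existence and isotopy of embeddings of manifolds when $k$ is large, and shows that the equivariance is superfluous. It does not give the range of $k$ which he conjectured, and it does not cover polyhedra. The diagonals cannot be discarded: Skopenkov \cite{Sk} showed that the maps induced on their complements are an incomplete invariant, even for connected manifolds.

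Douteau and Labeye \cite{DL} suggested that maps of configuration categories should correspond to stratified maps of Ran spaces. Part (i) of theorem~\ref{thm-main} is a precise statement of this kind. The idea that contractibility of the Ran space makes units redundant is due to Beilinson and Drinfeld, and is used for factorization homology in \cite[\S5.5]{HA}. A related statement for maps of non-unital operads is in \cite{HKK}. The model in section~\ref{sec-model} is a topological variant of the one in \cite{Ce}.

\section{Configuration categories, operads and embeddings} \label{sec-review}
This section collects the results on configuration categories which we use without proof. Manifolds are smooth and without boundary, and $M$, $N$ have dimensions $m,n\ge1$. Topological spaces are compactly generated and are identified with their singular simplicial sets when convenient. We write $\fin$ for a skeleton of the category of finite sets, $\sN$ for the nerve, and $\conf_S(M)$ for the space of injective maps $S\to M$. An $r$-simplex of $\sN\fin$ is a string $S_\bullet=(S_0\to\cdots\to S_r)$.

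The objects of $\con(M)$ are the elements of the spaces $\conf_S(M)$. A morphism from $x$ to $y$ over $f\co S\to T$ is a Moore path in $M^S$ from $x$ to $yf$ along which two coordinates, once equal, remain equal. We regard $\con(M)$ as a Segal space over $\sN\fin$. Allowing only configurations of at most $\ell$ points gives $\con(M;\ell)$. Put
\[ \sC(M,N)=\rmap_{\sN\fin}(\con(M),\con(N)),\quad
\sC_\ell(M,N)=\rmap_{\sN\fin}(\con(M;\ell),\con(N)). \]
These are formed with respect to degreewise weak equivalences. They are also the mapping spaces of $\infty$-categories over $\fin$; see \cite[Prop.2.4]{BWp}. Let $\sO_j$ be the poset of open subsets of $M$ diffeomorphic to a disjoint union of at most $j$ copies of $\RR^m$, and let $\sO=\bigcup_j\sO_j$.

\smallskip\noindent
\textbf{(A) Operads.} We have $\sC(\RR^m,\RR^n)\simeq\rmap(E_m,E_n)$ by \cite[\S7]{BW}. Compatibly, $\sC_\ell(\RR^m,\RR^n)$ is the derived mapping space between the $\ell$-truncated operads \cite[Thm.3.1]{W}. The estimates for the latter spaces in \cite{GW} show that $\sC(\RR^m,\RR^n)\to\sC_\ell(\RR^m,\RR^n)$ is at least $\ell$-connected if $n-m\ge3$.

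\smallskip\noindent
\textbf{(B) Locality.} The $\infty$-category of objects of $\con(N)$ over a configuration $y$ is equivalent to $\con(V)$, where $V$ is a tubular neighborhood of $y$. The map $\sC(M,N)\to\holim_{U\in\sO}\,\sC(U,N)$ is a weak equivalence. See \cite[\S3]{BW} and \cite{BWs}.

\smallskip\noindent
\textbf{(C) Finiteness.} If $M$ is the interior of a compact manifold, then the $\infty$-category $\con(M;\ell)$ has a finite presentation \cite[Thm.2.5]{BWp}. In particular it is a compact object of the $\infty$-category of $\infty$-categories.

\smallskip\noindent
\textbf{(D) Embeddings.} Let $\emb(M,N)$ be the space of locally flat topological embeddings. If $n-m\ge3$ and $n\ge5$, then $\emb(M,N)\to\sC(M,N)$ is a weak equivalence. Over the components which come from smooth embeddings this is \cite[Cor.1.3]{BWt}. The full statement is recorded in \cite[Rem.1.4]{BWt} as a consequence of the convergence theorem of Krannich and Kupers \cite[Thm.B]{KK}.

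\smallskip\noindent
\textbf{(E) Manifold calculus.} Let $\sF$ be a contravariant functor from $\sO$ to spaces which takes isotopy equivalences to weak equivalences, and put $T_j\sF=\holim_{\sO_j}\sF$. An open set $U\in\sO$ with $j$ components gives a $j$-cube $R\mapsto\sF(U_R)$, where $U_R$ is the union of the components in $R$. If all these cubes are $c$-cartesian, then $T_j\sF\to T_{j-1}\sF$ is $(c-jm)$-connected. This follows from the description of its homotopy fibers as section spaces over the manifold of unordered $j$-point configurations \cite[\S\S8,9]{W99}. The $j$-cube $R\mapsto\conf_R(N)$ is $((j-1)(n-2)+1)$-cartesian \cite[\S6.2]{MV}.

\section{Families of finite sets and separating maps}
A \emph{family} in $M$ over a space $B$ is a closed subspace $Z\subset B\times M$ whose fibers over $B$ are finite. Let $I(B,Z)$ be the space of continuous maps $Z\to N$ which are injective on each fiber. Every embedding $M\to N$ gives a point of $I(B,Z)$. There are three examples which matter to us.

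First take $B=M^k$, with fiber $\{x_1,\dots,x_k\}$ over $x$. This $Z$ is the union of the graphs of the $k$ projections. So $I(B,Z)$ is the space
\[ D_k(M,N)=\{\,F\co M^k\to N^k~|~F_i(x)=F_j(x)\Leftrightarrow x_i=x_j\,\} \]
of separating maps.

Next choose $z\in M$ and let $M^\infty=\bigcup_kM^k$ be the space of sequences which are eventually equal to $z$. Take the fiber over $x$ to be $\{x_1,x_2,\dots\}$. Now $I(B,Z)$ is the space $D_\infty(M,N)$ of sequences of continuous maps $F_i\co M^\infty\to N$ such that $F_i(x)=F_j(x)$ if and only if $x_i=x_j$.

Finally let $\Ran(M)$ be the set of nonempty finite subsets of $M$, with the final topology for the maps from all $M^k$. Take the fiber over $T$ to be $T$ itself. We write $R(M,N)$ for $I(B,Z)$ in this case. A point of it assigns an injection $T\to N$ to every $T$, continuously. The injection assigned to a subset of $T$ need not be the restriction of the one assigned to $T$.

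\begin{thm} \label{thm-main} Let $M$ be connected. For every $N$ there are weak equivalences
\begin{itemize}
\item[(i)] $R(M,N)\simeq\sC(M,N)$,
\item[(ii)] $D_\infty(M,N)\simeq\map(M^\infty,\sC(M,N))$.
\end{itemize}
They are compatible with the evident maps from $\emb(M,N)$ and from the space $\map(M^\infty,\emb(M,N))$, respectively.
\end{thm}

\begin{cor} \label{cor-operad} For all $m,n\ge1$, the space $\rmap(E_m,E_n)$ is weakly equivalent to the space of continuous maps $F\co\bigcup_k(\RR^m)^k\to\bigcup_k(\RR^n)^k$ such that $F_i(x)=F_j(x)$ if and only if $x_i=x_j$.
\end{cor}

\proof Take $z=0$. For $F\in D_\infty(\RR^m,\RR^n)$ the sequence $F(x)$ is eventually constant. Subtracting its eventual value is a deformation retraction onto the space in the statement. Now use (A), part (ii) of the theorem, and the contractibility of $(\RR^m)^\infty$. \qed

\begin{cor} If $M$ is connected, $n-m\ge3$ and $n\ge5$, then the maps
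\[ \emb(M,N)\lra R(M,N),\qquad \map(M^\infty,\emb(M,N))\lra D_\infty(M,N) \]
are weak equivalences.
\end{cor}

\proof Combine the theorem with (D). \qed

\medskip
In the next theorem $M$ need not be connected.

\begin{thm} \label{thm-finite} Let $M$ be closed and let $q\ge1$. There is an integer $k_0$, depending only on $M$ and $q$, such that the following holds for all $k\ge k_0$ and all $N$ with $n-m\ge3$ and $n\ge5$.
\begin{itemize}
\item[(i)] There is a locally flat embedding $M\to N$ if and only if there is a separating map $M^k\to N^k$.
\item[(ii)] Locally flat embeddings $f,g\co M\to N$ are locally flat isotopic if and only if $f^k$ and $g^k$ are homotopic through separating maps.
\item[(iii)] The map $\emb(M,N)\to D_k(M,N)$ is split injective on $\pi_i$ for $0<i<q$, for every base point.
\end{itemize}
\end{thm}

The bound on the codimension is needed. A knot $S^{n-2}\to S^n$ can be joined to the unknot through injective maps by shrinking the knotted part to a point, so (ii) fails in codimension two. Our $k_0$ comes from (C) and we make no attempt to estimate it. The proofs occupy the next three sections. Statement (D) is not used for theorem~\ref{thm-main} or corollary~\ref{cor-operad}.

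\section{Configurations over a simplex} \label{sec-model}
Let $P$ be a poset and let $Z\co P\to\fin$ be a functor. The pairs $(p,s)$ with $s\in Z(p)$ form a poset in which $(p,s)\le(p',s')$ if $p\le p'$ and $s$ is taken to $s'$. We write $|Z|$ for its geometric realization. It comes with a map to $|P|$. For $b\in|P|$, let $\min(b)$ be the least vertex at which $b$ has a nonzero barycentric coordinate. The fiber of $|Z|$ over $b$ is $Z(\min(b))$. The construction commutes with pullback along maps of posets.

In particular a string $S_\bullet$ gives a space $|S_\bullet|$ over $\Delta^r$. Let $\Delta^r_i$ be the face spanned by the vertices $e_i,\dots,e_r$. Each $s\in S_i$ determines a section of $|S_\bullet|$ over $\Delta^r_i$, which we call a \emph{sheet}, and $|S_\bullet|$ is the union of its sheets.

Let $X(N)$ be the simplicial space over $\sN\fin$ whose part $X(N)_{S_\bullet}$ over $S_\bullet$ is the space of maps $|S_\bullet|\to N$ injective on each fiber. The points of these spaces form a simplicial set $X^0(N)$, and $X(N)_{S_\bullet}$ is the simplicial set of lifts of $S_\bullet$ to $X^0(N)$. More generally,
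\begin{equation} \label{eqn-taut}
\map_{\sN\fin}(\sN P,X(N))=\map_{\sN\fin}(\sN P,X^0(N))=I(|P|,|Z|).
\end{equation}
Here $\sN P$ is viewed on the left as a discrete simplicial space, and we use the notation $I$ for fiberwise injections into $N$ even when no map to $M$ is given.

\begin{lem} \label{lem-fib} The map $X^0(N)\to\sN\fin$ is an inner fibration. Every edge over an injective map is cartesian, and injective maps have lifts with prescribed target.
\end{lem}

\proof The last assertion is clear: use a constant path. For the others, consider a lifting problem over $S_\bullet$ for the $i$-th horn of $\Delta^r$, where $r\ge2$ and $0<i\le r$. If $i=r$, assume that $S_{r-1}\to S_r$ is injective.

The horn contains $\Delta^r_1$, so only the sheets indexed by $S_0$ have to be extended. Together they make a map from the horn to $N^{S_0}$. Stratify $N^{S_0}$ by partitions of $S_0$. We need an extension to $\Delta^r$ which takes each $t$ to the stratum determined by $S_0\to S_{\min(t)}$. This is a horn filling problem in the opposite of the exit path simplicial set of $N^{S_0}$. The stratification is conical, so this simplicial set is an $\infty$-category in which the edges within one stratum are invertible \cite[Thm.A.6.4]{HA}. That settles the case $i<r$. If $i=r$, the last edge stays within one stratum. It is therefore invertible and the outer horn can be filled. \qed

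\medskip
It follows that $X^0(N)\to\sN\fin$ is a conservative categorical fibration. So $X(N)$ is a Segal space, Reedy fibrant over $\sN\fin$, and it represents the $\infty$-category $X^0(N)$. Derived maps into it can be computed as strict maps. Moreover the spaces in~(\ref{eqn-taut}), and their analogues for any category over $\fin$, are Kan complexes. Hence a natural transformation between functors over $\fin$, whose components lie over identity maps, induces a homotopy between the corresponding maps of these spaces.

\begin{lem} \label{lem-model} There are degreewise weak equivalences $\con(N)\to\hat X(N)\leftarrow X(N)$ over $\sN\fin$, natural for continuous families of injective maps.
\end{lem}

\proof Order $\Delta^r$ by declaring $t\preceq t'$ if $t_i+\cdots+t_r\le t'_i+\cdots+t'_r$ for all $i$. Let $\hat X(N)_{S_\bullet}$ consist of the maps $|S_\bullet|\to N$ which are injective over the vertices and have the following property: if two sheets over $\Delta^r_i$ take the same value at $t$, then they take the same value at all $t'\succeq t$. This defines a simplicial space containing $X(N)$.

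An $r$-simplex of $\con(N)$ consists of composable Moore paths, which we place on consecutive time intervals $[a_0,a_1],\dots,[a_{r-1},a_r]$. Each $s\in S_i$ has a trajectory defined on $[a_i,a_r]$. Evaluate it at time $\sum_ja_jt_j$ to get a map on the sheet of $s$. This defines $\con(N)\to\hat X(N)$.

Up to homotopy equivalence we may restrict to the case $a_j=j$. These simplices of $\con(N)$ correspond to the elements of $\hat X(N)_{S_\bullet}$ which are pulled back along $\rho$, the retraction of $\Delta^r$ onto the edge path $e_0e_1\cdots e_r$ that preserves $\sum_jjt_j$. The maps $(1-u)\,\id+u\rho$ preserve $\preceq$, preserve each $\Delta^r_i$ and fix the edge path. Precomposing the sheets with them gives a deformation retraction. So $\con(N)\to\hat X(N)$ is a degreewise weak equivalence.

Now $X(N)\to\hat X(N)$ is a map of Segal spaces which is the identity in degree $0$, and it remains to look at degree $1$. Over $f\co S\to T$ we are comparing two spaces of paths in $N^S$ from $\conf_S(N)$ to the stratum $\conf_{f(S)}(N)$, both pulled back along the bundle $\conf_T(N)\to\conf_{f(S)}(N)$. In one of them the paths remain in $\conf_S(N)$ until the last moment. In the other they may pass monotonically through the intermediate strata. The inclusion is a homotopy equivalence by Miller's theorem \cite{Mi}. \qed

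\medskip
From now on we use $X$ in place of $\con$.

\section{Forgetting points is unnecessary}
A family $(B,Z)$ has a fiberwise configuration category $\sE=\sE(B,Z)$. This is the simplicial space over $\sN\fin$ in which $\sE_{S_\bullet}$ is the space of pairs $(\beta,\gamma)$, where $\beta\co\Delta^r\to B$ is any map and $\gamma\co|S_\bullet|\to Z$ is a map over $\beta$ which is injective on each fiber. Composition with $\gamma$ gives
\begin{equation} \label{eqn-comp} I(B,Z)\lra\map_{\sN\fin}(\sE,X(N)). \end{equation}
Call the family \emph{triangulated} if $Z\to B$ is a simplicial map of simplicial complexes. It then has the form $|Z|\to|P|$, where $P$ is the set of simplices of $B$ ordered by reverse inclusion and $Z(p)$ is the set of simplices of $Z$ over $p$.

\begin{prop} \label{prop-key} For a triangulated family, (\ref{eqn-comp}) is a weak equivalence.
\end{prop}

The proof goes through a combinatorial substitute for $\sE$, defined for any poset $P$ and functor $Z\co P\to\fin$. Let $P^+$ be the category over $\fin$ whose objects over $S$ are the pairs $(p,a)$ with $p\in P$ and $a\co S\to Z(p)$ injective. There is one morphism $(p,a)\to(p',a')$ over $f\co S\to S'$ if $p\le p'$ and $Z(p\le p')\,a=a'f$, and none otherwise. We identify $P$ with the full subcategory on the objects $(p,\id)$.

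Let $\sL_{S_\bullet}$ be the poset of lifts of $S_\bullet$ to $P^+$, ordered by the natural transformations which lie over identity maps. The nerves of these posets form a simplicial space $\sL$ over $\sN\fin$. A $q$-simplex of $\sL_{S_\bullet}$ is a functor $[q]\times[r]\to P^+$, and its realization is a $q$-simplex of $\sE_{S_\bullet}$. So we have maps
\[ \sN P\lra\sL\lra\sE. \]

\begin{lem} \label{lem-LE} The map $\sL\to\sE$ is a degreewise weak equivalence.
\end{lem}

\proof By compactness we may assume that $P$ is finite. We use the following observation repeatedly. If $Q$ is a downward closed subset of a poset, then the set $O(Q)$ of points $b$ with $\min(b)\in Q$ is open. It deformation retracts to $|Q|$ by scaling down the barycentric coordinates outside $Q$, and the deformation preserves $\min$.

We show that $|\sL_{S_\bullet}|\to\sE_{S_\bullet}$ is a weak equivalence by induction on $r$, for all $P$ and $Z$ at once. If $r=0$, then $\sL_S$ is downward closed in the poset of all pairs $(p,a)$ with $a\co S\to Z(p)$ arbitrary, and $\sE_S=O(\sL_S)$. So the observation applies.

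Suppose $r>0$ and let $\lambda=(p,a)\in\sL_{S_r}$. Let $\sL^\lambda\subset\sL_{S_\bullet}$ consist of the lifts whose last term is $\le\lambda$. Let $\sE^\lambda\subset\sE_{S_\bullet}$ be the open set where the restriction to $e_r$, a point of $O(\sL_{S_r})$, has its least vertex $\le\lambda$. For each point of $\sE_{S_\bullet}$ there is a least $\lambda$ such that $\sE^\lambda$ contains it. The same is true for each simplex of the nerve of $\sL_{S_\bullet}$ and the subposets $\sL^\lambda$. Therefore
\[ \textup{hocolim}_\lambda\,\sE^\lambda\simeq\sE_{S_\bullet}\,,\qquad
\textup{hocolim}_\lambda\,|\sL^\lambda|\simeq|\sL_{S_\bullet}|, \]
by \cite[Thm.A.3.1]{HA} and its evident simplicial analogue. It is enough to show that $|\sL^\lambda|\to\sE^\lambda$ is a weak equivalence for each $\lambda$.

Put $P'=\{p'\in P~|~p'\le p\}$. Over $|P'|$ the space $|Z|$ is a disjoint union of cones, one for each element of $Z(p)$. Form $\sL$ and $\sE$ for $P'$ and the shorter string $S_0\to\cdots\to S_{r-1}$. Inside these, let $\sL'$ and $\sE'$ be the unions of components where each $s\in S_i$ lies in the cone indexed by $a(\bar s)$, with $\bar s$ the image of $s$ in $S_r$. By induction $|\sL'|\to\sE'$ is a weak equivalence.

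Let $\sE''\subset\sE^\lambda$ be the subspace where $\beta$ lands in $|P'|$. It contains the image of $|\sL^\lambda|$. Deleting the last vertex gives maps $\sL^\lambda\to\sL'$ and $\sE''\to\sE'$, compatible with the maps from $\sL$ to $\sE$. The first has a right adjoint, which appends $\lambda$. So two things remain to be checked.

\emph{The inclusion $\sE''\to\sE^\lambda$ is a weak equivalence.} For $u<1$ the map $t\mapsto(1-u)t+ue_r$ preserves $\min$, so precomposition with it acts on $\sE^\lambda$. For $u$ close to $1$ it moves any given compact subset into the subspace where $\beta$ lands in the open set $O(P')$, and it preserves that subspace. The deformation retraction of $O(P')$ onto $|P'|$ lifts to $|Z|$ by maps which are bijective on fibers. It deforms that subspace onto $\sE''$.

\emph{The map $\sE''\to\sE'$ is a trivial Kan fibration.} In a lifting problem we are given $(\beta,\gamma)$ over
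\[ C=(\partial\Delta^q\times\Delta^r)\cup(\Delta^q\times\Delta^{r-1}) \]
and must extend over $\Delta^q\times\Delta^r$. That product is the cone on $C$ whose apex is the barycenter of $\Delta^q\times\{e_r\}$. The function $\min$ on $\Delta^r$ is constant along each ray, except at the apex. Similarly the contraction $b\mapsto(1-u)b+up$ of $|P'|$ preserves $\min$ for $u<1$, and it lifts to the linear contractions of the cones which make up $|Z|$ over $|P'|$. Extend $\beta$ and $\gamma$ along the rays by these contractions, and use $(p,a)$ at the apex. The extension is continuous because each sheet lies in the cone prescribed by $a$. It is injective on fibers away from the apex because the given $\gamma$ is, and at the apex because $a$ is. \qed

\begin{lem} \label{lem-formal} Restriction $\map_{\sN\fin}(\sL,X(N))\to\map_{\sN\fin}(\sN P,X(N))$ is a weak equivalence.
\end{lem}

\proof Taking $q$-simplices of all the spaces $\sL_r$ gives the nerve of a category $P^+_q$. Its objects are the strings of $q$ morphisms in $P^+$ over identity maps. The simplicial space $\sL$ is the degreewise homotopy colimit over $[q]$ of these nerves.

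The inclusion $P^+\to P^+_q$ of constant strings has a retraction, evaluation at the first term. The resulting endofunctor of $P^+_q$ admits a natural transformation to the identity which lies over identity maps. By the remarks after lemma~\ref{lem-fib}, all $P^+_q$ therefore have the same space of maps to $X^0(N)$. So we may replace $\sL$ by $\sN P^+$.

Among the morphisms from $(p,a)$ to objects of $P$ there is an initial one, with target $(p,\id)$. It lies over the injection $a$. By lemma~\ref{lem-fib}, every functor $P\to X^0(N)$ over $\fin$ has a relative right Kan extension to $P^+$, and every functor $P^+\to X^0(N)$ over $\fin$ is such an extension. Now apply \cite[Prop.4.3.2.15]{HTT}. \qed

\proof[Proof of proposition~\ref{prop-key}] By the two lemmas, restriction along $\sN P\to\sE$ induces a weak equivalence on spaces of maps to $X(N)$. Its composition with (\ref{eqn-comp}) is the identification~(\ref{eqn-taut}). \qed

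\medskip
So far $M$ has played no part. The projection $Z\to M$ gives a map $\sE(B,Z)\to X(M)$. We may think of a point of $\sE_{S_\bullet}$ as a pair of a $\gamma\in X(M)_{S_\bullet}$ and a map $\beta\co\Delta^r\to B$ which \emph{covers} $\gamma$, in the sense that the fiber of $Z$ over $\beta(t)$ contains the values of $\gamma$ over $t$.

\begin{lem} \label{lem-dense} Let $M$ be connected.
\begin{itemize}
\item[(i)] For $B=\Ran(M)$, the map $\sE_{S_\bullet}\to X(M)_{S_\bullet}$ is a trivial Kan fibration.
\item[(ii)] For $B=M^\infty$, the inclusion $\sE_{S_\bullet}\to X(M)_{S_\bullet}\times\map(\Delta^r,M^\infty)$ is a weak equivalence.
\end{itemize}
\end{lem}

\proof (i) We are given a $q$-simplex $\gamma$ and a map $\beta$ covering it over $\partial\Delta^q\times\Delta^r$. We extend $\beta$ over $\Delta^q\times\Delta^r_i$ by downward induction on $i$. At stage $i$, first choose any extension, which is possible because $\Ran(M)$ is weakly contractible \cite{Han}. Then take its union with the values of $\gamma$ on the sheets indexed by $S_i$. This does not alter $\beta$ where it was already defined, because there it already contains those values.

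(ii) Consider a map from $\Delta^q$ to the target which takes $\partial\Delta^q$ into $\sE_{S_\bullet}$. It consists of a family $\gamma$ and a map $\beta\co\Delta^q\times\Delta^r\to M^k$ for some $k$. Each sheet gives a map $\Delta^q\times\Delta^r_i\to M$, which we extend to $\Delta^q\times\Delta^r$. The extensions are the coordinates of a map $E\co\Delta^q\times\Delta^r\to M^{k'}$. Since $M$ is connected, there is a homotopy $(E_u)$ from the constant map with value $(z,\dots,z)$ to $E$. Then $(\beta,E_u)$ is a homotopy of maps to $M^{k+k'}\subset M^\infty$ starting at $\beta$. It covers $\gamma$ over $\partial\Delta^q$ at all times, and over all of $\Delta^q$ at the end. \qed

\proof[Proof of theorem~\ref{thm-main}] We check first that the two families can be triangulated. Write $M=|L|$, where $L$ is the simplicial set of an ordered simplicial complex having $z$ as a vertex. Then $M^\infty$ is the realization of $\bigcup_kL^k$. Also $\Ran(M)$ is the realization of the simplicial set whose $p$-simplices are the nonempty finite sets of $p$-simplices of $L$. In both cases $Z$ is the realization of an evident simplicial subset of the product with $L$.

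A $p$-simplex of any of these simplicial sets is a collection of monotone maps from $[p]$ to the vertices of $L$. It is nondegenerate precisely when these maps are jointly injective. So faces of nondegenerate simplices are nondegenerate, and the projection $Z\to B$ preserves nondegeneracy. After two barycentric subdivisions, $Z\to B$ is a simplicial map of simplicial complexes.

Now proposition~\ref{prop-key} identifies $R(M,N)$ and $D_\infty(M,N)$ with spaces of derived maps from $\sE$ to $X(N)$. By lemma~\ref{lem-dense}, $\sE$ is degreewise weakly equivalent to $X(M)$ in the first case. In the second case it is degreewise weakly equivalent to the product of $X(M)$ with the constant simplicial space $M^\infty$. This proves (i) and (ii). For compatibility with embeddings, note that a family $(f_b)_{b\in B}$ of injective maps $M\to N$ gives the same map $\sE\to X(N)$ on either side, namely the one which applies $f_{\beta(t)}$ to the configuration over $t$. \qed

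\section{One power is enough}
Let $X_\ell(M)\subset X^0(M)$ be the full subcategory on the configurations with at most $\ell$ points. Thus $\sC_\ell(M,N)$ is the space of functors $X_\ell(M)\to X^0(N)$ over $\fin$. The first lemma holds in every codimension.

\begin{lem} \label{lem-cover} Let $M$ be the interior of a compact manifold and let $\ell\ge1$. There is an integer $k_0$ such that for all $k\ge k_0$ and all $N$, the standard map from $\emb(M,N)$ to $\sC_\ell(M,N)$ factors up to homotopy as
\[ \emb(M,N)\xrightarrow{\;f\mapsto f^k\;}D_k(M,N)\lra\sC_\ell(M,N). \]
\end{lem}

\proof Every $\infty$-category is a localization of a poset \cite[\S6.3.7]{Ker}. Choose a poset $Q$ and a functor $Q\to X_\ell(M)$ which is a localization at a set $W$ of morphisms. Then $X_\ell(M)$ is the filtered colimit of the localizations $P[W^{-1}]$ of the finite subposets $P\subset Q$. By (C), one of the functors $P[W^{-1}]\to X_\ell(M)$ has a section up to equivalence. Fix this $P$, which does not depend on $N$.

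The functor $P\to X_\ell(M)$ amounts to a functor $Z\co P\to\fin$ and a map $\gamma\co|Z|\to M$ which is injective on each fiber. Every functor $P\to X^0(N)$ over $\fin$ inverts $W$, since $X^0(N)\to\sN\fin$ is conservative. By~(\ref{eqn-taut}), the restriction map
\[ \sC_\ell(M,N)\lra I(|P|,|Z|) \]
therefore has a homotopy left inverse $\rho$.

The complex $|Z|$ has finitely many simplices $\sigma_1,\dots,\sigma_{k_0}$, and each projects isomorphically onto a simplex of $|P|$. So $\gamma|\sigma_i$ may be viewed as a map from a simplex of $|P|$ to $M$. A contractible subcomplex is a retract, so this map extends to $E_i\co|P|\to M$. For $k_0<i\le k$ put $E_i=E_1$. We obtain $E\co|P|\to M^k$.

For $F\in D_k(M,N)$ define $g_F\co|Z|\to N$ by
\[ g_F(w)=F_i(E(b))\qquad\textup{if $w\in\sigma_i$ lies over $b$.} \]
In this situation $E_i(b)=\gamma(w)$. Let $w\in\sigma_i$ and $w'\in\sigma_j$ lie over the same $b$. Since $F$ is separating and $\gamma$ is injective on fibers,
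\[ F_i(E(b))=F_j(E(b))\;\Leftrightarrow\;E_i(b)=E_j(b)\;\Leftrightarrow\;w=w'. \]
So $g_F$ is well defined and injective on fibers. It is continuous on each closed simplex and depends continuously on $F$. If $F=f^k$, then $g_F=f\gamma$, which is the restriction of the functor induced by $f$. Hence $F\mapsto\rho(g_F)$ is the required map. \qed

\medskip
For $M=\RR^m$, this and (A) show that a separating map $(\RR^m)^k\to(\RR^n)^k$ determines a derived map between the $\ell$-truncations of $E_m$ and $E_n$ once $k$ is large enough. It remains to recover the untruncated mapping space from a truncated one in a range of degrees.

\begin{lem} \label{lem-trunc} Suppose $n-m\ge3$. For $q\ge1$ put $j=q+m$ and $\ell=q+j(m+1)$. There is a map $\sC_\ell(M,N)\to T$ whose composition with $\sC(M,N)\to\sC_\ell(M,N)$ is $q$-connected.
\end{lem}

\proof Write $\sC$ and $\sC_\ell$ for the functors $U\mapsto\sC(U,N)$ and $U\mapsto\sC_\ell(U,N)$. We take $T=T_j\sC_\ell$. The composition in question is also the composition
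\begin{equation} \label{eqn-two} \sC(M,N)\lra T_j\sC\lra T_j\sC_\ell\,, \end{equation}
and we show that both arrows are $q$-connected.

Let $U\in\sO$ have components $U_s$ for $s\in S$, where $|S|\le\ell$. By (B), a configuration with one point in each component is a terminal object of $X_\ell(U)$. Evaluation there is a map $\sC_\ell(U,N)\to\conf_S(N)$. Let $y\in\conf_S(N)$ have tubular neighborhood $V=\coprod_sV_s$. By (B) again, the homotopy fiber over $y$ is the space of functors
\[ X_\ell(U)\lra X^0(V)\simeq\prod_sX^0(V_s) \]
over $\fin^S$. For a configuration $x$ in $U$ let $x_s$ be its part in $U_s$. The natural morphism $x_s\to x$ lies over an identity map in the $s$-th factor of $\fin^S$. So the $s$-th component of such a functor is determined by its restriction to $X_\ell(U_s)$, and the homotopy fiber is $\prod_s\sC_\ell(U_s,V_s)$. In other words, $\sC_\ell(U,N)$ is the homotopy pullback of
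\begin{equation} \label{eqn-local} \conf_S(N)\lra N^S\longleftarrow\prod_s\sC_\ell(U_s,N), \end{equation}
where the right-hand map has homotopy fibers $\sC_\ell(\RR^m,\RR^n)^S$. This description is natural for omitting components. It also holds without truncation.

For $i=|S|\ge2$ the cubes formed by the two products in~(\ref{eqn-local}) are cartesian. By (E), the cube $R\mapsto\sC(U_R,N)$ is therefore $((i-1)(n-2)+1)$-cartesian. So $T_i\sC\to T_{i-1}\sC$ has connectivity at least
\[ (i-1)(n-m-2)+1-m\;\ge\;i-m. \]
By (B), $\sC(M,N)$ is the homotopy limit of the $T_i\sC$. Hence the first arrow in~(\ref{eqn-two}) is $q$-connected.

By (A) and~(\ref{eqn-local}), the map $\sC(U,N)\to\sC_\ell(U,N)$ is $\ell$-connected for $U\in\sO_j$. A homotopy fiber of the second arrow in~(\ref{eqn-two}) therefore has the form $T_j\sF$, where $\sF$ has $(\ell-1)$-connected values on $\sO_j$ and $\sF(\emptyset)$ is contractible. An $i$-cube of $(\ell-1)$-connected spaces is $(\ell-i)$-cartesian. By (E), $T_j\sF$ is $(\ell-1-j(m+1))$-connected, that is, $(q-1)$-connected. So the second arrow is $q$-connected too. \qed

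\proof[Proof of theorem~\ref{thm-finite}] Choose $\ell$ as in lemma~\ref{lem-trunc} and then $k_0$ as in lemma~\ref{lem-cover}. Neither depends on $N$. For $k\ge k_0$ we have maps
\[ \emb(M,N)\lra D_k(M,N)\lra\sC_\ell(M,N)\lra T. \]
By the two lemmas and (D), their composition is $q$-connected. In particular it is bijective on $\pi_i$ for $i<q$. If $D_k(M,N)$ is nonempty, then so is $T$, and so is $\emb(M,N)$. If $f^k$ and $g^k$ lie in the same path component of $D_k(M,N)$, then $f$ and $g$ have the same image in $\pi_0T$, so they lie in the same path component of $\emb(M,N)$. The converse implications are clear. This proves (i) and (ii), and the map $D_k(M,N)\to T$ provides the splitting in (iii). \qed

\begin{thebibliography}{99}
\bibitem{BWs} P.~Boavida de Brito and M.~Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. 15 (2013).
\bibitem{BW} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018).
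\bibitem{BWp} P.~Boavida de Brito and M.~Weiss, \emph{Presentations of configuration categories}, arXiv:2312.17632.
\bibitem{BWt} P.~Boavida de Brito and M.~Weiss, \emph{The torus trick for configuration categories}, arXiv:2401.00799.
\bibitem{Ce} A.~Cepek, \emph{Higher-categorical combinatorics of configuration spaces of Euclidean space}, preprint, 2019.
\bibitem{DL} S.~Douteau and M.~Labeye, \emph{Old and new structures on Ran spaces: length structures, completeness, and conicality}, arXiv:2606.10952.
\bibitem{GKW} T.~Goodwillie, J.~Klein and M.~Weiss, \emph{A Haefliger style description of the embedding calculus tower}, Topology 42 (2003).
\bibitem{GW} F.~G\"oppl and M.~Weiss, \emph{A spectral sequence for spaces of maps between operads}, Algebr. Geom. Topol. 24 (2024).
\bibitem{Hae} A.~Haefliger, \emph{Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. 37 (1962/63).
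\bibitem{Han} D.~Handel, \emph{Some homotopy properties of spaces of finite subsets of topological spaces}, Houston J. Math. 26 (2000).
\bibitem{HKK} G.~Horel, M.~Krannich and A.~Kupers, \emph{Two remarks on spaces of maps between operads of little cubes}, arXiv:2211.00908.
\bibitem{KK} M.~Krannich and A.~Kupers, \emph{Infinity-operadic foundations for embedding calculus}, arXiv:2409.10991.
\bibitem{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Studies 170, 2009.
\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem{Ker} J.~Lurie, \emph{Kerodon}, kerodon.net.
\bibitem{Me1} S.~Melikhov, \emph{On maps with unstable singularities}, arXiv:math/0101047.
\bibitem{Me2} S.~Melikhov, \emph{Gauss-type formulas for link map invariants}, arXiv:1711.03530.
\bibitem{Mi} D.~Miller, \emph{Popaths and holinks}, J. Homotopy Relat. Struct. 4 (2009).
\bibitem{MV} B.~Munson and I.~Voli\'c, \emph{Cubical homotopy theory}, Cambridge Univ. Press, 2015.
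\bibitem{Sk} A.~Skopenkov, \emph{Classification of embeddings below the metastable dimension}, arXiv:math/0607422.
\bibitem{Web} C.~Weber, \emph{Plongements de poly\`edres dans le domaine m\'etastable}, Comment. Math. Helv. 42 (1967).
\bibitem{W99} M.~Weiss, \emph{Embeddings from the point of view of immersion theory, Part I}, Geom. Topol. 3 (1999).
\bibitem{W} M.~Weiss, \emph{Truncated operads and simplicial spaces}, Tunis. J. Math. 1 (2019).
\end{thebibliography}

\end{document}
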